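# A ZFC bound on the number of countable levels of a locally compact scattered space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Juhász, Shelah, Soukup and Szentmiklóssy proved that, after adding Cohen reals to a model $V$, a locally compact scattered space has at most $(2^{\aleph_0})^V$ countable levels. We prove in ZFC that such a space has at most $\aleph_4$ countable levels, however large the continuum is. More generally, it has at most $\lambda^{+4}$ levels of size at most $\lambda$, for every infinite cardinal $\lambda$. We also obtain smaller bounds in arbitrary ccc extensions. In particular, no ccc forcing over a model of $2^{\aleph_0}\le\aleph_2$ adds such a space of countable width and height $\omega_3$.

## 1. Introduction

An *LCS space* is a locally compact, scattered Hausdorff space. We write $X^{(\alpha)}$ for the $\alpha$-th Cantor–Bendixson derivative of $X$ and $I_\alpha(X)$ for the set of isolated points of $X^{(\alpha)}$. The *height* $\operatorname{ht}(X)$ is the least $\alpha$ with $X^{(\alpha)}=\emptyset$. The *levels* of $X$ are the sets $I_\alpha(X)$ for $\alpha<\operatorname{ht}(X)$, and the *width* $\operatorname{wd}(X)$ is the supremum of their cardinalities. The $n$-th cardinal successor of $\lambda$ is denoted by $\lambda^{+n}$.

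For infinite cardinals $\lambda<\kappa$ with $\kappa$ regular, consider the following statement.

> $(\ast)_{\lambda,\kappa}$: No LCS space contains pairwise disjoint nonempty sets $E_\alpha$ $(\alpha<\kappa)$ of size at most $\lambda$ such that $E_\beta\subseteq\overline{E_\alpha}$ whenever $\alpha<\beta$.

Since $\overline{I_\alpha(X)}=X^{(\alpha)}$, this implies that every LCS space has fewer than $\kappa$ levels of size at most $\lambda$.

### Previously known results

A regular scattered space satisfies $|X^{(\alpha)}|\le 2^{|I_\alpha(X)|}$, so it has at most $2^{\aleph_0}$ countable levels. Without local compactness this is optimal: there are zero-dimensional scattered spaces of countable width and any height below $(2^{\aleph_0})^+$ [1, 3]. To my knowledge, no better upper bound was known in ZFC for LCS spaces either.

Better bounds were known in particular models.

- Just [6] showed that there is no LCS space of countable width and height $\omega_2$ after adding Cohen reals to a model of CH. In [4], the nonexistence of such spaces of height $\kappa$ is derived from a combinatorial principle $C^s(\kappa)$.
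- The main theorem of Juhász, Shelah, Soukup and Szentmiklóssy [3, Theorem 2.1] states that $(\ast)_{\omega,\kappa}$ holds after adding any number of Cohen reals to $V$, where $\kappa=((2^{\aleph_0})^+)^V$.
- Kunen [7] obtained the same conclusion for random real extensions, and for ccc finite support products of isomorphic posets of size at most $2^{\aleph_0}$.

In the other direction, LCS spaces of countable width and any height below $\omega_2$ exist in ZFC (Juhász and Weiss [5]). Height $\omega_2$ is consistent (Baumgartner and Shelah [1]), even for hereditarily separable spaces (Brech and Koszmider [2]). All heights below $\omega_3$ are consistent (Martínez [8]).

### New results

Our main theorem needs no forcing hypothesis, and its bound does not depend on cardinal arithmetic.

**Theorem A (ZFC).** *Let $\lambda$ be an infinite cardinal. No LCS space contains a strictly decreasing sequence of length $\lambda^{+5}$ of closed subspaces of density at most $\lambda$. Hence $(\ast)_{\lambda,\lambda^{+5}}$ holds, and every LCS space has at most $\lambda^{+4}$ levels of size at most $\lambda$. In particular, every LCS space has at most $\aleph_4$ countable levels.*

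An LCS space is the union of its levels, and each level is discrete. So we immediately obtain the following.

**Corollary (ZFC).** *Every infinite LCS space $X$ satisfies $|X|\le \operatorname{wd}(X)^{+4}$. There is no LCS space of countable width and height $\omega_5$. An LCS space with no uncountable discrete subspace, for example a hereditarily separable one, has at most $\aleph_4$ points.*

By Stone duality, a superatomic Boolean algebra of countable width has cardinality at most $\aleph_4$.

When the ground model continuum is small, we obtain lower values in all ccc extensions.

**Theorem B.** *Let $V[G]$ be an extension of $V$ by any ccc forcing.*

*(a) If $V\models 2^{\aleph_0}\le\aleph_3$, then $(\ast)_{\omega,\omega_4}$ holds in $V[G]$. So LCS spaces in $V[G]$ have at most $\aleph_3$ countable levels.*

*(b) If $V\models 2^{\aleph_1}=\aleph_2$, then $(\ast)_{\omega,\omega_3}$ holds in $V[G]$. So LCS spaces in $V[G]$ have at most $\aleph_2$ countable levels.*

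*(c) If $V\models 2^{\aleph_0}\le\aleph_2$, then in $V[G]$ every LCS space of width at most $\aleph_2$ has at most $\aleph_2$ countable levels. In particular, there is no LCS space of countable width and height $\omega_3$ in $V[G]$.*

The bound $\aleph_2$ in (b) and (c) is optimal. The ccc forcing of [1] adds an LCS space of countable width and height $\omega_2$ whenever there is a function with property $\Delta$. Such a function exists under $\square_{\omega_1}$, and hence in $L$ (see [11]).

These results compare with [3] and [7] as follows.

- If $(2^{\aleph_0})^V\ge\aleph_4$, the bound $(2^{\aleph_0})^V$ is replaced by $\aleph_4$, with no restriction on the forcing.
- If $V$ satisfies $2^{\aleph_0}=\aleph_3$ or $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$, the theorem of [3] holds for every ccc forcing.
- If $V$ satisfies $2^{\aleph_0}=\aleph_2<2^{\aleph_1}$, we extend the bound of [3] to every ccc forcing only for spaces of width at most $\aleph_2$.
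- Over models of CH, the bound $\aleph_1$ of [3] cannot be lowered, by [5]. It cannot be extended to all ccc forcings either, by the example above.

We do not decide whether $\aleph_3$ or $\aleph_4$ countable levels are consistent.

The proof follows the plan of Shelah's $\aleph_{\omega_4}$ theorem in pcf theory [10], in which one closes off along a guessing sequence. The pcf argument uses a property of closed unbounded sets that general scattered spaces need not have. We replace it with a compactness argument (Section 2) and a ZFC principle for guessing regressive functions (Section 3). The proof of that principle adapts Shelah's proof of club guessing.

## 2. Towers

We use three standard facts. Open subspaces of LCS spaces are LCS. The compact open sets form a base of any LCS space. The isolated points of a scattered space are dense in it.

Throughout this section, $\lambda$ is an infinite cardinal and $\kappa>\lambda$ is regular. A *$(\lambda,\kappa)$-tower* is a decreasing sequence $\langle F_\alpha:\alpha<\kappa\rangle$ of nonempty closed subsets of an LCS space, each of density at most $\lambda$, with $\bigcap_{\alpha<\kappa}F_\alpha=\emptyset$.

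**Lemma 1.** *Suppose there is no $(\lambda,\kappa)$-tower. Then no LCS space contains a strictly decreasing $\kappa$-sequence of closed subspaces of density at most $\lambda$, and $(\ast)_{\lambda,\kappa}$ holds.*

*Proof.* Suppose $\langle F_\alpha:\alpha<\kappa\rangle$ is such a strictly decreasing sequence in $X$, and let $F$ be its intersection. Each $F_\alpha\setminus F$ is nonempty and open in $F_\alpha$, so it has density at most $\lambda$. These sets form a $(\lambda,\kappa)$-tower in the LCS space $X\setminus F$, a contradiction.

Now suppose $\langle E_\alpha:\alpha<\kappa\rangle$ violates $(\ast)_{\lambda,\kappa}$. The sets $\overline{E_\alpha}$ decrease and have density at most $\lambda$. If $\overline{E_\alpha}=\overline{E_\beta}$, then an isolated point of this set lies in $E_\alpha\cap E_\beta$, so $\alpha=\beta$. Thus the closures decrease strictly, contrary to the first part. ∎

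For the rest of the section, fix a $(\lambda,\kappa)$-tower $\langle F_\alpha:\alpha<\kappa\rangle$ in an LCS space $X$. Choose dense sets $D_\alpha\subseteq F_\alpha$ with $|D_\alpha|\le\lambda$. For each limit ordinal $\xi<\kappa$, put
$$Z_\xi=\bigcap_{\alpha<\xi}F_\alpha,$$
and let $J_\xi$ be the set of isolated points of $Z_\xi$. Then $Z_\xi\supseteq F_\xi$, and $J_\xi$ is dense in $Z_\xi$. For each $x\in J_\xi$, fix a compact open set $K(\xi,x)\subseteq X$ with
$$K(\xi,x)\cap Z_\xi=\{x\}.$$

Since the $F_\alpha$ are closed and decreasing, we have:

> **(C)** A compact set disjoint from $Z_\xi$ is disjoint from $F_\gamma$ for some $\gamma<\xi$. Every compact set is disjoint from $F_\gamma$ for some $\gamma<\kappa$.

For $U,K\subseteq X$, say that $U$ *decides $K$ on $F_\gamma$* if $K\cap F_\gamma$ is either contained in $U$ or disjoint from $U$. This property persists when $\gamma$ increases.

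**Lemma 2.** *Let $\xi<\kappa$ be a limit ordinal.*

*(a) If $U$ is compact open and $x\in J_\xi$, then $U$ decides $K(\xi,x)$ on $F_\gamma$ for some $\gamma<\xi$.*

*(b) For distinct $x,y\in J_\xi$ there is a least ordinal $\gamma(x,y)<\xi$ such that*
$$K(\xi,x)\cap K(\xi,y)\cap F_{\gamma(x,y)}=\emptyset.$$
*If $J\subseteq J_\xi$ and the ordinals $\gamma(x,y)$, for distinct $x,y\in J$, are bounded below $\xi$, then $|J|\le\lambda$.*

*(c) If $\operatorname{cf}(\xi)>\lambda^+$, then $|J_\xi|\le\lambda$.*

Part (c) is essentially [9, Proposition 1.1].

*Proof.* (a) If $x\in U$, apply (C) to $K(\xi,x)\setminus U$. If $x\notin U$, apply (C) to $K(\xi,x)\cap U$.

(b) The compact set $K(\xi,x)\cap K(\xi,y)$ misses $Z_\xi$, so $\gamma(x,y)$ exists by (C). Let $\gamma<\xi$ bound these ordinals on $J$. The sets $K(\xi,x)\cap F_\gamma$, for $x\in J$, are then pairwise disjoint, nonempty and open in $F_\gamma$. Each meets $D_\gamma$, so $|J|\le\lambda$.

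(c) If $\operatorname{cf}(\xi)>\lambda^+$, any $J\subseteq J_\xi$ of size $\lambda^+$ would satisfy the hypothesis of (b). ∎

For $\gamma<\kappa$, a point $e\in D_\gamma$ and a family $\mathcal K$ of open sets, put
$$\operatorname{St}(\gamma,e,\mathcal K)=D_\gamma\cap\bigcup\{K\in\mathcal K:e\in K\}.$$
Let $b(\gamma,\mathcal K)$ be the least $\alpha\in[\gamma,\kappa)$ such that, for every $e\in D_\gamma$,
$$\overline{\operatorname{St}(\gamma,e,\mathcal K)}\text{ is compact}\quad\Longrightarrow\quad\overline{\operatorname{St}(\gamma,e,\mathcal K)}\cap F_\alpha=\emptyset .$$
This ordinal exists by (C), because $|D_\gamma|\le\lambda<\operatorname{cf}(\kappa)$. It is important that the function $b$ is defined without reference to the set $U$ in the next lemma.

**Lemma 3.** *Let $U$ be compact, let $\gamma<\kappa$, and let $H$ be a set of ordinals of order type $\lambda^+$. For $i\in H$, let $\mathcal K_i$ be a family of open sets, each of which is decided by $U$ on $F_\gamma$. Then there is $i^*\in H$ such that the ordinal*
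$$\alpha=b\Bigl(\gamma,\bigcup_{k\in H\cap i^*}\mathcal K_k\Bigr)$$
*satisfies $K\cap U\cap F_\alpha=\emptyset$ for every $K\in\bigcup_{i\in H}\mathcal K_i$.*

*Proof.* Put $\mathcal K=\bigcup_{i\in H}\mathcal K_i$. For each pair $(e,e')\in D_\gamma\times D_\gamma$ whose two entries lie in a common member of $\mathcal K$, choose $i\in H$ such that $\mathcal K_i$ has such a member. At most $\lambda$ indices are chosen, so all of them lie below some $i^*\in H$. Writing $\mathcal K^*=\bigcup_{k\in H\cap i^*}\mathcal K_k$, we have
$$\operatorname{St}(\gamma,e,\mathcal K^*)=\operatorname{St}(\gamma,e,\mathcal K)\qquad\text{for all }e\in D_\gamma. \tag{1}$$

Let $\alpha=b(\gamma,\mathcal K^*)$ and $K\in\mathcal K$. Since $F_\alpha\subseteq F_\gamma$, we may assume that $K\cap U\cap F_\gamma\ne\emptyset$. Then $K\cap F_\gamma$ is a nonempty open subset of $F_\gamma$ contained in $U$. Pick $e\in K\cap D_\gamma$, so that $e\in U$, and put $Y=\operatorname{St}(\gamma,e,\mathcal K)$.

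If $e\in K'\in\mathcal K$, then $K'\cap F_\gamma$ meets $U$ and is therefore contained in $U$. Hence $Y\subseteq U$, and $\overline Y$ is compact. By (1) and the definition of $b$, we get $\overline Y\cap F_\alpha=\emptyset$.

On the other hand, $Y$ contains $K\cap D_\gamma$, which is dense in $K\cap F_\gamma$. Thus $K\cap F_\alpha\subseteq K\cap F_\gamma\subseteq\overline Y$, and so $K\cap F_\alpha=\emptyset$. ∎

## 3. Guessing regressive functions

For regular cardinals $\mu<\theta$, let $S^\theta_\mu=\{i<\theta:\operatorname{cf}(i)=\mu\}$. This set is stationary in $\theta$. An ordinal-valued function $h$ on it is *regressive* if $h(i)<i$ for all $i$.

**Proposition 4.** *Let $\lambda$ be an infinite cardinal, $\mu=\lambda^{+3}$, $\theta=\lambda^{+4}$ and $S=S^\theta_\mu$. There is a family $\mathcal H$ of at most $\theta$ subsets of $S$, each of order type $\lambda^+$, such that for every regressive $h:S\to\theta$ some $H\in\mathcal H$ satisfies*
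$$\sup h[H]<\min H.$$

*Proof.* We first recall a standard covering fact. For each $1\le n<\omega$, there is a family of at most $\lambda^{+n}$ sets that is cofinal in $([\lambda^{+n}]^{\le\lambda^+},\subseteq)$. For $n=1$, take $\{\lambda^+\}$. For the inductive step, every subset of $\lambda^{+(n+1)}$ of size at most $\lambda^+$ is contained in an ordinal $\delta$ of cardinality $\lambda^{+n}$. So it suffices to take the union of cofinal families for these ordinals $\delta$.

Fix such a cofinal family $\mathcal C\subseteq[\theta]^{\le\lambda^+}$ with $|\mathcal C|\le\theta$. For a regressive $g:S\to\theta$, an ordinal $j<\theta$ and a set $C\in\mathcal C$, put
$$A(g,j,C)=\{i\in C\cap S: g(i)\le j<i\}.$$
Whenever $|A(g,j,C)|=\lambda^+$, take the initial segment of $A(g,j,C)$ of order type $\lambda^+$. Let $\mathcal H_g$ be the family of all these initial segments, as $j$ and $C$ vary. Then $|\mathcal H_g|\le\theta$. We claim that some $\mathcal H_g$ is as required.

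Suppose not. For each regressive $g$, choose a regressive $g'$ such that no $H\in\mathcal H_g$ satisfies $\sup g'[H]<\min H$. Define functions $g_\varepsilon$ on $S$, for $\varepsilon\le\lambda^{++}$, by
$$g_0(i)=0,\qquad g_{\varepsilon+1}(i)=\max\{g_\varepsilon(i),g'_\varepsilon(i)\},\qquad g_\varepsilon(i)=\sup_{\zeta<\varepsilon}g_\zeta(i)\ \text{ for limit }\varepsilon.$$
All these functions are regressive, since every $i\in S$ has cofinality $\lambda^{+3}>\lambda^{++}$.

By Fodor's lemma, there is $j<\theta$ such that
$$T=\{i\in S:g_{\lambda^{++}}(i)=j\}$$
is stationary. Every element of $T$ is greater than $j$. Choose $C\in\mathcal C$ with $|C\cap T|=\lambda^+$.

The sets $A_\varepsilon=A(g_\varepsilon,j,C)$, for $\varepsilon<\lambda^{++}$, form a decreasing sequence with $C\cap T\subseteq A_\varepsilon\subseteq C$. Since $|C|=\lambda^+$, each has size $\lambda^+$, and $A_\varepsilon=A_{\varepsilon+1}$ for some $\varepsilon<\lambda^{++}$.

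Let $H$ be the initial segment of this $A_\varepsilon$ of order type $\lambda^+$. Then $H\in\mathcal H_{g_\varepsilon}$. As $H\subseteq A_{\varepsilon+1}$, every $i\in H$ satisfies
$$g'_\varepsilon(i)\le g_{\varepsilon+1}(i)\le j<\min H.$$
This contradicts the choice of $g'_\varepsilon$. ∎

## 4. Proof of Theorem A

Let $\mu$, $\theta$, $S$ and $\mathcal H$ be as in Proposition 4, and put $\kappa=\theta^+=\lambda^{+5}$. By Lemma 1, it suffices to show that there is no $(\lambda,\kappa)$-tower. Suppose $\langle F_\alpha:\alpha<\kappa\rangle$ is one, and use the notation of Section 2.

For $\xi<\kappa$ of cofinality $\mu$, let
$$\mathcal L_\xi=\{K(\xi,x):x\in J_\xi\}.$$
By Lemma 2(c), $|\mathcal L_\xi|\le\lambda$.

**Step 1: closing off.** Define by recursion a strictly increasing continuous function $c:\theta\to\kappa$, with $c(0)=0$, such that for every $i<\theta$,
$$c(i+1)>b\Bigl(c(j),\bigcup_{k\in H\cap i}\mathcal L_{c(k)}\Bigr)\qquad\text{for all }j\le i\text{ and }H\in\mathcal H. \tag{2}$$
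The right side depends only on values of $c$ that are already defined. It makes sense because $\operatorname{cf}(c(k))=\mu$ for $k\in S$, by continuity. At each step at most $\theta$ ordinals below $\kappa$ have to be exceeded, so the recursion can be carried out.

Let $\beta=\sup_{i<\theta}c(i)$. Then $\beta<\kappa$, so we can choose a compact open set $U$ with $U\cap F_\beta\ne\emptyset$.

**Step 2: guessing.** Let $i\in S$. By Lemma 2(a), each member of $\mathcal L_{c(i)}$ is decided by $U$ on some $F_\gamma$ with $\gamma<c(i)$. There are at most $\lambda$ members, while $\operatorname{cf}(i)>\lambda$ and $c(i)=\sup_{j<i}c(j)$. Hence there is $h(i)<i$ such that $U$ decides every member of $\mathcal L_{c(i)}$ on $F_{c(h(i))}$.

By Proposition 4, there is $H\in\mathcal H$ such that $j=\sup h[H]$ is less than $\min H$. Thus, for every $i\in H$, the set $U$ decides every member of $\mathcal L_{c(i)}$ on $F_{c(j)}$.

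**Step 3: the contradiction.** Apply Lemma 3 with $\gamma=c(j)$ and $\mathcal K_i=\mathcal L_{c(i)}$, obtaining $i^*\in H$. Since $j<i^*$, inequality (2) shows that the ordinal $\alpha$ of that lemma is less than $c(i^*+1)$. Therefore
$$K\cap U\cap F_{c(i^*+1)}=\emptyset\qquad\text{for all }i\in H\text{ and }K\in\mathcal L_{c(i)}. \tag{3}$$

Take $i\in H$ with $i>i^*+1$. Then
$$F_\beta\subseteq Z_{c(i)}\subseteq F_{c(i^*+1)}.$$
So the open set $U$ meets $Z_{c(i)}$, and it therefore contains a point $x$ of the dense subset $J_{c(i)}$. But then
$$x\in K(c(i),x)\cap U\cap F_{c(i^*+1)},$$
contradicting (3). ∎

## 5. Proof of Theorem B

Let $V[G]$ be a ccc extension of $V$. The two models have the same cardinals and cofinalities. We also use the standard covering property of ccc forcing: if $f\in V[G]$ maps $A\in V$ into $B\in V$, then there is a function $\varphi\in V$ on $A$ such that each $\varphi(a)$ is a subset of $B$, countable in $V$, with $f(a)\in\varphi(a)$.

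Countable sets from the ground model will take the place of the guessing family $\mathcal H$.

**Lemma 5.** *Let $\mu\in\{\omega_1,\omega_2\}$ and $\theta=\mu^+$, and suppose $V\models 2^{\aleph_0}\le\theta$. Then in $V[G]$ there is no $(\omega,\theta^+)$-tower such that $|J_\xi|\le\theta$ for all $\xi<\theta^+$ of cofinality $\mu$.*

*Proof.* Work in $V[G]$ and suppose there is such a tower. Let $S=S^\theta_\mu$, which is the same set in both models. For each $\xi<\theta^+$ of cofinality $\mu$, enumerate $J_\xi=\{x_{\xi,t}:t<\theta\}$, allowing repetitions, and write $K_{\xi,t}=K(\xi,x_{\xi,t})$.

Let $\mathcal A=([S\times\theta]^{\le\omega})^V$. By Hausdorff's formula, $\theta^{\aleph_0}=\theta\cdot2^{\aleph_0}=\theta$ in $V$, so $|\mathcal A|=\theta$. As in Section 4, construct a strictly increasing continuous $c:\theta\to\theta^+$ such that
$$c(i+1)>b\bigl(c(j),\{K_{c(k),t}:(k,t)\in R\}\bigr) \tag{4}$$
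whenever $j\le i<\theta$, $R\in\mathcal A$ and $R\subseteq i\times\theta$. Let $\beta=\sup_{i<\theta}c(i)$, and choose a compact open set $U$ meeting $F_\beta$.

For $i\in S$, the set $U$ meets $Z_{c(i)}$, so we can choose $g(i)<\theta$ with $x_{c(i),g(i)}\in U$. Take $\varphi\in V$ such that each $\varphi(i)$ is a countable subset of $\theta$ containing $g(i)$.

Since $\mu$ is uncountable, Lemma 2(a) gives, for each $i\in S$, an ordinal $h(i)<i$ such that $U$ decides every member of the countable family
$$\mathcal K_i=\{K_{c(i),t}:t\in\varphi(i)\}$$
on $F_{c(h(i))}$. Take $\psi\in V$ such that each $\psi(i)$ is a countable subset of $\theta$ containing $h(i)$, and put $h^*(i)=\sup(\psi(i)\cap i)$. Then $h^*\in V$, and $h(i)\le h^*(i)<i$ for all $i\in S$.

By Fodor's lemma in $V$, there are $j<\theta$ and a set $H\subseteq S$ of order type $\omega_1$, with $H\in V$, on which $h^*$ is constantly $j$. In particular, $j<\min H$. Apply Lemma 3 to $U$, $\gamma=c(j)$ and $\langle\mathcal K_i:i\in H\rangle$, obtaining $i^*\in H$. The set
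$$R=\{(k,t):k\in H\cap i^*,\ t\in\varphi(k)\}$$
belongs to $V$ and is countable there, so $R\in\mathcal A$. By (4) and Lemma 3,
$$K\cap U\cap F_{c(i^*+1)}=\emptyset\qquad\text{for all }i\in H\text{ and }K\in\mathcal K_i.$$
Take $i\in H$ with $i>i^*+1$, and let $K=K_{c(i),g(i)}$. Then $K\in\mathcal K_i$, and the displayed intersection contains $x_{c(i),g(i)}$. This is a contradiction. ∎

*Proof of Theorem B(a).* By Lemma 2(c), every $(\omega,\omega_4)$-tower has $J_\xi$ countable whenever $\operatorname{cf}(\xi)=\omega_2$. Lemma 5 with $\mu=\omega_2$ therefore shows that there is no $(\omega,\omega_4)$-tower in $V[G]$. Apply Lemma 1. ∎

*Proof of Theorem B(b).* We have $2^{\aleph_0}\le\aleph_2$ in $V$. By Lemma 1 and Lemma 5 with $\mu=\omega_1$, it suffices to show that every $(\omega,\omega_3)$-tower in $V[G]$ satisfies $|J_\xi|\le\aleph_2$ whenever $\operatorname{cf}(\xi)=\omega_1$.

Suppose instead that $y_\alpha$ $(\alpha<\omega_3)$ are distinct points of such a $J_\xi$. Fix an increasing sequence $\langle\xi_\nu:\nu<\omega_1\rangle$ cofinal in $\xi$. In the notation of Lemma 2(b), define $f:[\omega_3]^2\to\omega_1$ by
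$$f(\{\alpha,\alpha'\})=\min\{\nu:\gamma(y_\alpha,y_{\alpha'})\le\xi_\nu\}.$$
By the covering property, some $f^*:[\omega_3]^2\to\omega_1$ in $V$ dominates $f$ pointwise.

In $V$ we have $\omega_3=(2^{\aleph_1})^+$. The Erdős–Rado theorem $(2^{\aleph_1})^+\to(\aleph_2)^2_{\aleph_1}$ thus gives a set $W\subseteq\omega_3$ of size $\aleph_2$ such that $f^*$ is constant on $[W]^2$. The ordinals $\gamma(x,y)$ are then bounded below $\xi$ on the uncountable set $\{y_\alpha:\alpha\in W\}$. This contradicts Lemma 2(b). ∎

*Proof of Theorem B(c).* In $V[G]$, suppose that $\operatorname{wd}(X)\le\aleph_2$ and that $\langle\rho_\alpha:\alpha<\omega_3\rangle$ is a strictly increasing sequence of indices of countable levels of $X$. Put $\rho=\sup_{\alpha<\omega_3}\rho_\alpha$. The sets
$$F_\alpha=X^{(\rho_\alpha)}\setminus X^{(\rho)}$$
form an $(\omega,\omega_3)$-tower in the LCS space $X\setminus X^{(\rho)}$.

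For a limit $\xi<\omega_3$, let $\sigma=\sup_{\alpha<\xi}\rho_\alpha$. Then $\sigma<\rho$ and $Z_\xi=X^{(\sigma)}\setminus X^{(\rho)}$. Hence $J_\xi=I_\sigma(X)$, which has size at most $\aleph_2$. This contradicts Lemma 5 with $\mu=\omega_1$. ∎

## References

1. J. E. Baumgartner and S. Shelah, *Remarks on superatomic Boolean algebras*, Ann. Pure Appl. Logic 33 (1987), 109–129.
2. C. Brech and P. Koszmider, *Thin-very tall compact scattered spaces which are hereditarily separable*, Trans. Amer. Math. Soc. 363 (2011), 501–519.
3. I. Juhász, S. Shelah, L. Soukup and Z. Szentmiklóssy, *Cardinal sequences and Cohen real extensions*, Fund. Math. 181 (2004), 75–88; arXiv:math/0404322.
4. I. Juhász, L. Soukup and Z. Szentmiklóssy, *Combinatorial principles from adding Cohen reals*, arXiv:math/9605211.
5. I. Juhász and W. Weiss, *On thin-tall scattered spaces*, Colloq. Math. 40 (1978), 63–68.
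6. W. Just, *Two consistency results concerning thin-tall Boolean algebras*, Algebra Universalis 20 (1985), 135–142.
7. K. Kunen, *Compact scattered spaces in forcing extensions*, Fund. Math. 185 (2005), 261–266.
8. J. C. Martínez, *A consistency result on thin-very tall Boolean algebras*, Israel J. Math. 123 (2001), 273–284.
9. J. C. Martínez and L. Soukup, *On cardinal sequences of length $<\omega_3$*, arXiv:1810.11052.
10. S. Shelah, *Cardinal Arithmetic*, Oxford Logic Guides 29, Oxford University Press, 1994.
11. S. Todorcevic, *Walks on Ordinals and Their Characteristics*, Progress in Mathematics 263, Birkhäuser, 2007.
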